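\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{Theorem}{\sc Theorem}[section]
\newtheorem{Corollary}[Theorem]{\sc Corollary}
\newtheorem{Proposition}[Theorem]{\sc Proposition}
\newtheorem{Lemma}[Theorem]{\sc Lemma}
\theoremstyle{remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\PP}{{\mathbb P}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\cC}{{\mathcal C}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cJ}{{\mathcal J}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cO}{{\mathcal O}}
\newcommand{\cQ}{{\mathcal Q}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cT}{{\mathcal T}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cY}{{\mathcal Y}}
\newcommand{\fa}{{\mathfrak a}}
\newcommand{\fb}{{\mathfrak b}}
\newcommand{\fS}{{\mathfrak S}}
\newcommand{\cHom}{{\mathcal Hom}}
\DeclareMathOperator{\Hom}{Hom}
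\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Restriction of stable sheaves and Higgs sheaves to hypersurfaces of small degree in arbitrary characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a slope stable reflexive sheaf of rank $r$ on a normal projective variety of dimension $n$ remains stable on a general hypersurface of any degree $m\ge 3r+7$. For a single polarization, degree $O(r^{2/(n-1)})$ also suffices. The bounds do not depend on the Chern classes, the degree or singularities of the variety, or the characteristic. They hold for logarithmic Higgs sheaves as well, and they give a restriction theorem for strong stability.
\end{abstract}

\section*{Introduction}

Let $X$ be a normal projective variety of dimension $n\ge 2$ over an algebraically closed field $k$, and fix ample line bundles $L_1,\dots,L_{n-1}$ on $X$. Stability means slope stability, taken with respect to $(L_1,\dots,L_{n-1})$ on $X$ and with respect to $(L_2,\dots,L_{n-1})$ on a hypersurface. Let $\cE$ be a stable reflexive sheaf of rank $r\ge 2$. In the classical case of a smooth polarized variety, Mehta and Ramanathan \cite{MR} showed that $\cE|_H$ is stable for a general $H\in|L_1^{m}|$ with $m\gg0$. We are interested in how large $m$ has to be.

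In characteristic zero there are bounds that involve $\cE$ only through its rank. Flenner's theorem \cite{Fl} gives \emph{semi}stability of $\cE|_H$, for a single very ample polarization $L$, when $m$ is of order $(L^n r^2)^{1/(n-1)}$. Balaji and Koll\'ar \cite{BK} showed that on a surface one obtains stability after multiplying this degree by about $r^2/2$. This gives a bound of order $r^4$.

In positive characteristic Maruyama \cite{Ma} treated semistable sheaves of rank $r<n$, but the general results \cite{La1,La2} involve the discriminant $\Delta(\cE)$. For normal varieties Langer proved in \cite[Theorem 0.1]{La3} that $\cE|_H$ is stable for every normal $H\in|L_1^m|$ if
\[
m>\left\lfloor \frac{r-1}{r}\int_X\Delta(\cE)L_2\cdots L_{n-1}+\frac1{dr(r-1)}+\frac{(r-1)\beta_r}{dr}\right\rfloor .
\]
Here $d=L_1^2L_2\cdots L_{n-1}$, and $\beta_r$ is a term of order $r^4$ that depends on $T_X$ and on the characteristic. He proved an analogue for logarithmic Higgs sheaves and general $H$, with a further condition on $m$ coming from $T_X(\log D)$ (see \cite[Theorem 0.3]{La3}). Arbitrary normal varieties in characteristic zero were recently treated in \cite{La4}.

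\medskip

We show that for general $H$ all these terms can be replaced by a small function of the rank. From now on $L_1$ is very ample. For an integer $r\ge2$ we say that $m$ is \emph{$r$-large} if at least one of the following conditions holds:
\begin{enumerate}
\item[(a)] $m\ge 3r+7$;
\item[(b)] $L_1=\dots=L_{n-1}$ and $\displaystyle\binom{\lfloor m/2\rfloor+n-1}{n-1}\ge r^2+r+2$.
\end{enumerate}

\begin{Theorem}\label{Main1}
Let $k$ have arbitrary characteristic and let $m$ be $r$-large.
\begin{enumerate}
\item If $\cE$ is a stable reflexive sheaf of rank at most $r$, then $\cE|_H$ is stable for a general $H\in|L_1^m|$.
\item If $\cE_1,\cE_2$ are semistable reflexive sheaves of the same slope and of ranks at most $r$, then for a general $H\in|L_1^m|$ their restrictions are semistable and $\Hom(\cE_1,\cE_2)\to\Hom(\cE_1|_H,\cE_2|_H)$ is bijective.
\end{enumerate}
\end{Theorem}

The same bounds work for Higgs sheaves, which we understand in the sense of \cite{La3}.

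\begin{Theorem}\label{Main2}
Let $D$ be a reduced effective Weil divisor on $X$. Let $(\cE,\theta)$ be a stable (resp.\ semistable) reflexive logarithmic Higgs sheaf of rank at most $r$ on $(X,D)$. If $m$ is $r$-large and $H\in|L_1^m|$ is general, then the logarithmic Higgs sheaf $(\cE,\theta)|_H$ on $(H,D\cap H)$ is stable (resp.\ semistable).
\end{Theorem}

Frobenius pullback multiplies the discriminant by $p^2$ but keeps the rank. So Theorem \ref{Main1} applies with one $m$ to all reflexive Frobenius pullbacks of a sheaf, and we get the following corollary. For strong semistability, a result of this kind was proven in \cite[Theorem 3.1]{La2} under an assumption on $\Omega_X$.

\begin{Corollary}
Let $k$ be uncountable of characteristic $p>0$ and let $m$ be $r$-large. A strongly stable (resp.\ strongly semistable) reflexive sheaf of rank at most $r$ remains so on a very general $H\in|L_1^m|$.
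\end{Corollary}

Unlike in \cite[Theorem 0.1]{La3}, our hypersurfaces are general. This cannot be avoided if the bound is independent of the discriminant (see \cite{Br}). Example \ref{example} shows that on $\PP^n$ one needs $\binom{m+n-1}{n-1}>r$. So the linear growth in (a) is optimal on surfaces, in every characteristic. We do not determine the best linear coefficient, which lies between $1$ and $3$. For $n\ge3$ we also leave a gap between our bounds and the lower bound, which has order $r^{1/(n-1)}$.

\medskip

As in \cite{Fl}, we differentiate a subsheaf of $\cE|_H$ with respect to $H$. In positive characteristic the derivative may vanish, and then we descend to a geometrically non-reduced hypersurface, an idea taken from \cite{La2}. The derivative is a family of Kronecker modules, and our main technical result is a vanishing theorem for such families. To pass from semistability to stability we degenerate $H$ to a reducible hypersurface, as in \cite{MR} and \cite{BK}. Two components suffice, because the vanishing theorem also holds for linear subsystems of codimension at most $r$.

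Section 1 contains preliminaries. In Section 2 we study Kronecker modules with an action of a symmetric group. Section 3 is devoted to the vanishing theorem. In Section 4 we prove Theorems \ref{Main1} and \ref{Main2} and give the example.

\subsection*{Notation}

An open subset is \emph{big} if its complement has codimension at least $2$. All sheaves are coherent, and $\cG(x)$ is the fibre of $\cG$ at a point $x$. We write $F$ for the absolute Frobenius morphism and $\fS_I$ for the group of permutations of a set $I$.

\section{Preliminaries}

\subsection{Sheaves with operators}

Fix a sheaf $\cT$ on $X$. A \emph{$\cT$-sheaf} on an $X$-scheme is a sheaf $\cG$ with an $\cO$-linear map $\cT\otimes\cG\to\cG$. Morphisms and subsheaves of $\cT$-sheaves respect this map. Stability, $\mu_{\max}$ and $\mu_{\min}$ refer to such subsheaves. Ordinary sheaves correspond to $\cT=0$.

Let $K\supset k$ be a field and let $Y$ be a regular big open subset of an integral hypersurface $\bar Y\subset X_K$. The degree of a divisor on $Y$ is the intersection number of its closure with $L_2\cdots L_{n-1}$. We consider sheaves on $Y$ modulo codimension $2$, so we may replace a torsion free sheaf by its reflexive hull.

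We index Harder--Narasimhan filtrations by slopes: $\cG^\lambda$ is the largest subsheaf of $\cG$ with $\mu_{\min}\ge\lambda$. Morphisms preserve these filtrations, and
\begin{equation}\label{integral}
\mu(\cS)-\mu(\cQ)=\int_\RR\Big(\frac{\rk\cS^\lambda}{\rk\cS}-\frac{\rk\cQ^\lambda}{\rk\cQ}\Big)\,d\lambda .
\end{equation}
Semistable $\cT$-sheaves of a fixed slope form, together with $0$, an abelian category of finite length. Since the $L_i$ are ample, its subobjects are saturated in codimension one. So taking the fibre at a point of codimension one is an exact and faithful functor.

\begin{Lemma}\label{hom}
Assume that $K$-points are dense in $Y$, and let $\cG_1,\cG_2$ be objects of this category. If $\cG_1$ has a unique maximal proper subobject, then $\dim\Hom(\cG_1,\cG_2)\le\rk\cG_2$. If $\cG_2$ has a unique simple subobject, then $\dim\Hom(\cG_1,\cG_2)\le\rk\cG_1$.
\end{Lemma}

\begin{proof}
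In the first case we can assume by left exactness that $\cG_2$ is simple. Then $\Hom(\cG_1,\cG_2)$ is zero or isomorphic to the division algebra $\End\cG_2$. The fibre of $\cG_2$ at a general $K$-point is a nonzero module over this algebra, which gives the bound. The second case is dual.
\end{proof}

\begin{Lemma}\label{open}
Let $\cE$ be a reflexive $\cT$-sheaf on $X$, and let $H_\eta$ be the generic member of $|L_1^m|$, considered over some extension $K$ of its field of definition. If $\cE|_{H_\eta}$ is semistable, then $\cE|_H$ is semistable for general $H$. If $\cE|_{H_\eta}$ is stable with endomorphism ring $K$, then $\cE|_H$ is stable for general $H$.
\end{Lemma}

\begin{proof}
Semistability is invariant under field extensions. In the second case, for a finite extension $K'/K$ the subobjects of $\cE|_{H_\eta}\otimes_KK'$ on $H_\eta$ correspond to $K$-subspaces of $K'$. Only the trivial ones are preserved by $K'$, so $\cE|_{H_\eta}$ is geometrically stable.

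Both assertions now follow from openness, which is proven as in \cite[Proposition 2.3.1]{HL}. That proof needs boundedness of the saturated subsheaves $\cS\subset\cE|_H$ of slope bounded below. Embed $\cE$ into a sum of copies of some $L_1^a$. Then $\det\cS=L_1^{a\rk\cS}(-G)$, where $G$ is effective and $G\cdot L_2\cdots L_{n-1}$ is bounded. As the $L_i$ are ample, $G\cdot L_1^{n-2}$ is bounded too. So Grothendieck's lemma \cite[Lemma 1.7.9]{HL} applies.
\end{proof}

For bound (b) we need two more facts about ordinary sheaves on $Y$. In characteristic $p$, for $e\gg0$ the quotients of the Harder--Narasimhan filtration of $F^{e*}\cG$ are strongly semistable. Tensor products of strongly semistable sheaves (of semistable sheaves, in characteristic zero) are semistable. For smooth varieties and nef polarizations see \cite[Theorem 2.7 and Section 6]{La1}; the second fact goes back to \cite{RR}. They extend to $Y$ by taking a smooth alteration, since Harder--Narasimhan filtrations descend along separable covers and purely inseparable covers are dominated by powers of $F$.

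\subsection{Generic hypersurfaces}\label{generic}

Let $\pi:X\to\PP^n$ be a finite morphism such that $A=\pi^*\cO(1)$ is a power of $L_1$. Let $W\subset H^0(\PP^n,\cO(1))\subset H^0(X,A)$ be a subspace of dimension at least $3$. Its base locus has codimension at least $3$, and we denote by $X^\circ$ the complement of this locus in $X_{\rm reg}$. Fix $m\ge1$ and set
\[
V=\Sym^mW,\qquad M=\ker(V\otimes\cO_{X^\circ}\to A^m).
\]
The total space of $M$ is $\cU=\{(x,f)\in X^\circ\times V: f(x)=0\}$. Let $K=k(V)$ and let $Y$ be the generic fibre of $\cU\to V$. It is a regular big open subset of an integral hypersurface $\bar Y\subset X_K$. Since $\cU$ is a vector bundle over $X^\circ$, every line bundle on $Y$ comes from $X^\circ$. For a $K$-subspace $U\subset V_K$ we set
\[
M_U=\ker(U\otimes\cO_Y\to A^m|_Y).
\]

In characteristic $p$, for $q=p^e$ we can replace the coordinates of $\pi$ by their $q$-th powers. This gives data of the same type, with $A^q$ in place of $A$. We denote them by $V_q$, $M_q=F^{e*}M$, $\cU_q$, $K_q$ and $Y_q$. The morphism $F^e:Y\to Y$ factors into finite flat morphisms
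\[
Y\longrightarrow Y_q\stackrel{\varphi}{\longrightarrow}Y .
\]
The first comes from the relative Frobenius morphism of $\cU/X^\circ$, and the second is a base change of $F^e_{X^\circ}$. Pullback along either map multiplies degrees by a positive constant. If $z_i$ are linear coordinates on the generic fibre of $M$, then $k(Y)=k(X)(z_i)$ and $k(Y_q)=k(X)(z_i^q)$. In characteristic zero we allow only $q=1$.

\subsection{Derivatives and descent}

The relative tangent bundle of $\cU_q/X^\circ$ is $M_q$. Its sections differentiate sections of any sheaf pulled back from $X$, and this action commutes with $\cT$. Let $\cE,\cE_1,\cE_2$ be reflexive $\cT$-sheaves on $X$. Then a saturated $\cT$-subsheaf $\cS\subset\cE|_{Y_q}$ and a morphism $\phi:\cE_1|_{Y_q}\to\cE_2|_{Y_q}$ have \emph{derivatives}
\[
M_q\otimes\cS\to(\cE|_{Y_q})/\cS,\qquad M_q\otimes\cE_1|_{Y_q}\to\cE_2|_{Y_q},
\]
which are morphisms of $\cT$-sheaves.

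\begin{Lemma}\label{descent}
Let $\cS\subset\cE|_Y$ be a saturated $\cT$-subsheaf. Assume that whenever $\cS$ descends to $Y_q$, its derivative on $Y_q$ is zero. Then $\cS$ is the restriction of a $\cT$-subsheaf of $\cE$. The same holds for morphisms $\cE_1|_Y\to\cE_2|_Y$.
\end{Lemma}

\begin{proof}
Choose a basis of the generic fibre of $\cE$ over $k(X)$. The derivative vanishes exactly when the affine coordinates of $\cS$ in the Grassmannian are killed by all $k(X)$-derivations of $k(Y_q)$. In characteristic zero this means that they lie in $k(X)$. In characteristic $p$ it means that $\cS$ descends to $Y_{pq}$. By induction the coordinates then lie in $\bigcap_qk(Y_q)=k(X)$.

For a morphism the same argument gives a rational map $\cE_1\dashrightarrow\cE_2$ on $X$. It has no poles, because $Y\to X$ is flat and its image contains all points of codimension one.
\end{proof}

\section{Auxiliary results on Kronecker modules}

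\subsection{Semistability}\label{Kronecker}

A \emph{Kronecker module} consists of vector spaces $S,Q$ of dimensions $s,t\ge1$ over a field, together with a linear space of maps $S\to Q$. For a pair of subspaces $P=(S',Q')$ we set
\[
\Theta(P)=\frac{\dim S'}{s}-\frac{\dim Q'}{t}.
\]
We have $\Theta(P+P')+\Theta(P\cap P')=\Theta(P)+\Theta(P')$. The module is \emph{semistable} if $\Theta(P)\le0$ for every invariant pair $P$.

Every module has a Harder--Narasimhan filtration, which is preserved by its endomorphisms. Its quotients have dimensions $(s_i,t_i)$ with strictly decreasing ratios $s_i/t_i\in[0,\infty]$. Semistability is preserved by finite field extensions, since over the original field the extended module is a sum of copies of the given one.

We will use King's criterion \cite{Ki}: if matrices $\alpha_1,\dots,\alpha_l$ span a semistable module, then there exist $a>0$ and a polynomial $\Phi$ with $\Phi(\alpha_1,\dots,\alpha_l)\ne0$ such that
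\[
\Phi(g_2x_1g_1^{-1},\dots,g_2x_lg_1^{-1})=(\det g_2)^{as}(\det g_1)^{-at}\,\Phi(x_1,\dots,x_l)
\]
for all $g_1\in {\rm GL}_s$ and $g_2\in{\rm GL}_t$.

\subsection{Symmetric configurations of subspaces}

Group actions in this section are semilinear, i.e., the group may also act on the base field.

Let $G$ be a vector space with subspaces $G_i$ indexed by a finite set $I$. For a nonempty $J\subset I$ define the degree of a subspace $C\subset G$ as $|J|^{-1}\sum_{i\in J}\dim(C\cap G_i)$. Let $G_J^\lambda$ be the corresponding Harder--Narasimhan filtration, indexed by slopes. A linear map between two such configurations that respects the subspaces with indices in $J$ also respects these filtrations.

The proof of the next lemma uses an argument familiar from the study of vertices of Brascamp--Lieb polytopes (cf.\ \cite{Va}).

\begin{Lemma}\label{barycentre}
Assume that $\fS_I$ acts on $G$ with $gG_i=G_{g(i)}$. If $|J|\ge\dim G$, then $G_J^\lambda=G_I^\lambda$ for all $\lambda$.
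\end{Lemma}

\begin{proof}
The filtration $G_I^\bullet$ is $\fS_I$-invariant. So its quotients are again symmetric configurations, and they have the same slopes for $I$ and for $J$. Thus we can assume that $G$ is semistable for $I$, and we need to show that it is semistable for $J$.

Set $h_i(C)=\dim(C\cap G_i)-\dim C\cdot\dim G_i/\dim G$ and
\[
\Omega=\Big\{\omega\in\RR_{\ge0}^I:\ \sum\omega_i=1,\ \ \sum\omega_ih_i(C)\le0\ \text{ for all }C\subset G\Big\}.
\]
The $h_i$ take finitely many values, so $\Omega$ is a polytope. It is nonempty by assumption. Let $\omega$ be a vertex, with support $J_0$. Call $C$ \emph{tight} if $\sum\omega_ih_i(C)=0$. We always have
\[
h_i(C+C')+h_i(C\cap C')\ge h_i(C)+h_i(C').
\]
So sums and intersections of tight subspaces are tight, and equality holds above for tight $C,C'$ and $i\in J_0$.

Take a maximal chain $0=C_0\subsetneq\dots\subsetneq C_l=G$ of tight subspaces. Suppose that $|J_0|>\dim G\ge l$. Then there is a nonzero $\eta\in\RR^{J_0}$ with $\sum\eta_i=0$ such that $h=\sum\eta_ih_i$ vanishes on the chain. For tight $C$ the subspace $C_{j-1}+(C\cap C_j)$ equals $C_{j-1}$ or $C_j$. Hence
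\[
h(C\cap C_j)-h(C\cap C_{j-1})=h\big(C_{j-1}+(C\cap C_j)\big)-h(C_{j-1})=0,
\]
and so $h(C)=0$. Then $\omega\pm\epsilon\eta\in\Omega$ for small $\epsilon$, which is impossible for a vertex.

Therefore $|J_0|\le\dim G$, and by symmetry we can assume that $J_0\subset J$. Averaging $\omega$ over $\fS_J$ shows that $G$ is semistable for $J$.
\end{proof}

\subsection{Filtrations of symmetric Kronecker modules}\label{filtrations}

Let $N$ be a finite set and let $\fS_N$ act on $S$ and $Q$. Suppose that we are given subspaces $\fb$ and $\fa_I$ ($I\subset N$) of $\Hom(S,Q)$ such that
\[
g\fb=\fb,\qquad g\fa_I=\fa_{g(I)},\qquad \fa_I=\sum_{I'\subset I,\ |I'|\le2}\fa_{I'} .
\]
An \emph{$I$-filtration} is a decreasing family of pairs $P^i=(S^i,Q^i)$, $i\in\ZZ$, equal to $(S,Q)$ for $i\ll0$ and to $0$ for $i\gg0$, such that
\[
\fa_IS^i\subset Q^i,\qquad \fb S^i\subset Q^{i-1}.
\]
Its \emph{weight} is $\sum_i\Theta(P^i)$. Let $\delta\ge0$ be the maximum of $\Theta$ on $\fa_N$-invariant pairs.

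\begin{Proposition}\label{weight}
Assume that $s,t\le r$, that $|N|\ge r+2$, and that the module $\fa_N+\fb$ is semistable. Then there exists $I\subset N$ such that every $I$-filtration has weight at most $|N\setminus I|\cdot\delta$.
\end{Proposition}

\begin{proof}
Let $P^\bullet$ be an $N$-filtration and let $e$ be the number of indices $i$ with $\Theta(P^i)>0$. If $S^i=S^{i+1}$ or $Q^{i-1}=Q^i$, then $P^i$ is $\fb$-invariant and so $\Theta(P^i)\le0$. Hence both $S$ and $Q$ have at least $e$ nonzero graded pieces. In particular $e\le r$. The weight of $P^\bullet$ is at most $e\delta$.

So there are $N$-filtrations of maximal weight. They are closed under sums, and therefore we can choose one that is $\fS_N$-invariant. From now on $P^\bullet$ and $e$ refer to this filtration. If $e=0$ we take $I=N$. Otherwise all graded pieces of $S$ and $Q$ have dimension at most $\rho=r-e+1$.

On the associated graded pair, $\fa_N$ acts with degree $0$ and $\fb$ with degree $-1$. Call $I\subset N$ \emph{good} if $\Theta\le0$ on all graded subpairs invariant under $\fa_I$ and $\fb$. The set $N$ is good. Indeed, the preimages in $P^i$ of the pieces of an invariant graded subpair $R$ form an $N$-filtration, whose weight is that of $P^\bullet$ plus $\Theta(R)$.

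\medskip

\emph{Claim. If $I$ is good and $|I|\ge\rho+2$, then $I\setminus\{i\}$ is good for all $i\in I$.}

Suppose not. By symmetry none of these sets is good. Among the graded subpairs invariant under $\fa_{I\setminus\{i\}}$ and $\fb$, let $R_i$ be the largest one that maximizes $\Theta$. Then $\Theta(R_i)>0$ and $\fS_I$ permutes the $R_i$. So the $R_i$ give a symmetric configuration in each graded piece of $S$ and of $Q$. The Harder--Narasimhan filtrations of these configurations form a family of $\fb$-invariant graded subpairs $R^\lambda$.

Let $I'\subset I$ with $|I'|\le2$. Then $\fa_{I'}$ preserves $R_i$ for all $i\in J=I\setminus I'$, and $|J|\ge\rho$. By Lemma \ref{barycentre} it preserves $R^\lambda$. Thus $R^\lambda$ is $\fa_I$-invariant. But $\int_0^1\Theta(R^\lambda)\,d\lambda=\Theta(R_i)>0$, so $I$ is not good. This proves the claim.

\medskip

Since $|N|-e\ge\rho+1$, there is a good $I$ with $|N\setminus I|=e$. Let $\tilde P^\bullet$ be an $I$-filtration. For $j\in\ZZ$ the images of $\tilde P^{i+j}\cap P^i$ in $P^i/P^{i+1}$ form a graded subpair $R(j)$, invariant under $\fa_I$ and $\fb$. Using bases adapted to both filtrations we get
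\[
\text{weight}(\tilde P^\bullet)-\text{weight}(P^\bullet)=\sum_j\Theta(R(j))\le0 .
\]
So the weight of $\tilde P^\bullet$ is at most $e\delta$.
\end{proof}

\section{A vanishing theorem on generic hypersurfaces}

We use the notation of Subsection \ref{generic}. For $r\ge1$ and $c\ge0$ we say that \emph{condition $(*_{r,c})$ holds} if
\begin{enumerate}
\item[(a)] $\dim W=3$ and $m\ge r+c+4$, or
\item[(b)] $\dim W=n+1$, $L_1=\dots=L_{n-1}$ and $\binom{m+n-1}{n-1}\ge r^2+c+2$.
\end{enumerate}
If this condition holds for $Y$, then it holds for every $Y_q$.

\begin{Theorem}\label{vanishing}
Assume $(*_{r,c})$ and let $U\subset V_K$ have codimension at most $c$. Let $\cS,\cQ$ be torsion free $\cT$-sheaves on $Y$ of ranks at most $r$, and let $\alpha:M_U\otimes\cS\to\cQ$ be a morphism.
\begin{enumerate}
\item If $\mu_{\min}(\cS)>\mu_{\max}(\cQ)$, then $\alpha=0$.
\item If $\cS$ and $\cQ$ are semistable of the same slope, then the image of $\alpha$ is zero or a saturated subsheaf of that slope.
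\end{enumerate}
\end{Theorem}

We deduce this from a statement about ordinary sheaves.

\begin{Proposition}\label{key}
Under the same assumptions, if $\alpha$ defines a semistable Kronecker module at the generic point of $Y$, then $\mu(\cS)\le\mu(\cQ)$.
\end{Proposition}

\begin{proof}[Proof of Theorem \ref{vanishing}]
For (1), choose $\mu_0$ with $\mu_{\min}(\cS)>\mu_0>\mu_{\max}(\cQ)$ and suppose that $\alpha\ne0$. The Harder--Narasimhan filtration of the generic Kronecker module is $\cT$-invariant. So it gives filtrations of $\cS$ and $\cQ$ by saturated $\cT$-subsheaves.

Let $(\cS_i,\cQ_i)$, $1\le i\le l$, be the quotients whose ranks $s_i,t_i$ are both nonzero. We have $l\ge1$, since $\alpha\ne0$. Apart from them there can only be a first quotient with zero $\cQ$-part and a last one with zero $\cS$-part. Therefore
\[
\sum_{i\le j}t_i(\mu(\cQ_i)-\mu_0)<0\quad(1\le j\le l),\qquad \sum_{i\le l}s_i(\mu(\cS_i)-\mu_0)>0 .
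\]
The ratios $s_i/t_i$ are positive and decreasing, so summation by parts gives $\sum s_i(\mu(\cQ_i)-\mu_0)<0$. Hence $\mu(\cS_i)>\mu(\cQ_i)$ for some $i$. This contradicts Proposition \ref{key}.

In (2), part (1) shows that the image has $\mu_{\min}\ge\mu(\cQ)$, which implies the assertion.
\end{proof}

\subsection{Proof of Proposition \ref{key} in case (a)}

Suppose that $\mu(\cS)>\mu(\cQ)$. We degenerate $Y$ to a union of $m$ members of $|W|$ and obtain a contradiction with Proposition \ref{weight}. Let $s,t$ be the ranks of $\cS,\cQ$.

\medskip

\emph{Step 1: the degeneration.} Let $\ell_1,\dots,\ell_m$ be generic elements of $W$ and let $g$ be a generic element of $V$, all independent. Let $k'$ be the field generated by their coordinates, put $R=k'[\tau]_{(\tau)}$ and
\[
\cY=\{\ell_1\cdots\ell_m+\tau g=0\}\subset X^\circ_R .
\]
The coefficients of this equation define an embedding $K\subset k'(\tau)$, and the generic fibre of $\cY$ is the corresponding base change of $Y$. The group $\fS_m$ acts on $\cY$ by permuting the $\ell_j$, and it acts trivially on $K$.

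The special fibre is the reduced union of the regular integral divisors $\Gamma_j=\{\tau=\ell_j=0\}$. No three of them meet, since any three $\ell_j$ span $W$. The section $g$ does not vanish on their intersections, so $\cY$ is regular. For $j\ne1$ we have $\cO(\Gamma_j)|_{\Gamma_1}\simeq A|_{\Gamma_1}$. Let $d>0$ be the degree of this line bundle.

\medskip

\emph{Step 2: the limit of $M_U$.} Let $U_R$ be the intersection of $U\otimes_Kk'(\tau)$ with $V_R$. Its reduction $\bar U\subset V_{k'}$ is $\fS_m$-invariant of codimension at most $c$. For $I\subset\{1,\dots,m\}$ put
\[
T_I=\Big(\prod_{j\notin I}\ell_j\Big)\cdot\Sym^{|I|}W_{k'}\subset V_{k'} .
\]
If $|I|\ge3$, then $T_I=\sum_{j\in I}T_{I\setminus\{j\}}$. So $T_I$ is the sum of the $T_{I'}$ with $I'\subset I$ and $|I'|\le2$.

The dimension of $T_I+\bar U$ depends only on $|I|$. Suppose that it is the same for $|I|=a$ and $|I|=a+1$, where $a\ge1$. Then the subspace $T_I+\bar U$ is the same for all $I$ of these two sizes. It contains every $T_{I'}$ with $|I'|\le2$, so it equals $V_{k'}$. It follows that $T_I+\bar U=V_{k'}$ for $|I|\ge c+1$.

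Put $I_0=\{2,\dots,c+2\}$ and $N=\{c+3,\dots,m\}$, so that $|N|\ge r+2$. Choose a projection ${\rm pr}:V_{k'}\to\bar U$ whose kernel lies in $T_{I_0}$. It does not change a form modulo $\ell_j$ for $j\notin I_0$. For $I\subset N$ it maps $T_{I_0\cup I}$ onto $\bar U\cap T_{I_0\cup I}$.

In particular $\bar U$ generates $A^m$ on $\Gamma_1$, and by symmetry on every $\Gamma_j$. So the kernel $\cM$ of $U_R\otimes\cO_\cY\to A^m$ is a subbundle along the special fibre. Let $\bar U_j\subset\bar U$ consist of the forms divisible by $\ell_j$. Then $\bar U_j\otimes\cO$ is a subbundle of $\cM|_{\Gamma_j}$.

Let $\mathcal V$ be the space of maps $v:A^{-1}|_{\Gamma_1}\to\cM|_{\Gamma_1}$ whose restriction to the scheme $\Gamma_1\cap\Gamma_j$ takes values in $\bar U_j\otimes\cO$ for all $j\in N$. We claim that $\bar U_1$ and the images of the $v\in\mathcal V$ span the generic fibre of $\cM|_{\Gamma_1}$. Indeed, for $i\ne1$ and $a,b\in W$ the map
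\[
x\longmapsto{\rm pr}\Big(\big(a(x)\ell_i-\ell_i(x)a\big)\cdot b\prod_{j\ne1,i}\ell_j\Big)
\]
belongs to $\mathcal V$. Modulo $\ell_1$ our forms become binary forms. For general $a$, the first factor is a nonzero linear form vanishing at $x$. By Lagrange interpolation the second factors span all binary forms of degree $m-1$. This proves the claim.

\medskip

\emph{Step 3: semistable reduction.} We follow Langton's method \cite{Lt}. Let $\cO$ be the local ring of $\cY$ at the generic point of $\Gamma_1$. Consider pairs of $\cO$-lattices $\Lambda_S,\Lambda_Q$ in the generic fibres of the pullbacks of $\cS,\cQ$ such that $\alpha(\cM\otimes\Lambda_S)\subset\Lambda_Q$. Let $\vol$ denote the signed length of a lattice relative to one spanned by a basis defined over $k(Y)$. Then the function
\[
\frac{\vol\Lambda_S}{s}-\frac{\vol\Lambda_Q}{t}
\]
is bounded above. Indeed, evaluate King's polynomial $\Phi$ on the matrices of suitable fixed sections of $\cM$, in bases of the two lattices. The value is a nonzero element of $\cO$, and its valuation is a constant minus $ast$ times our function.

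The function is discrete, so it has a maximum. The maximizing pairs are closed under sums, so one of them is invariant under the stabilizer of $1$ in $\fS_m$. Its reduction $(S,Q)$ is a semistable Kronecker module over $k(\Gamma_1)$, since the preimage of an invariant pair with $\Theta>0$ would give a larger value.

We transport these lattices to the other $\Gamma_j$ by $\fS_m$. This gives equivariant reflexive sheaves $\cS_\cY,\cQ_\cY$ on $\cY$ and an extension $\alpha:\cM\otimes\cS_\cY\to\cQ_\cY$. These sheaves are locally free at points of codimension $2$. Degrees are preserved by specialization, and by symmetry they are divided equally among the $\Gamma_j$. So
\[
\mu(\cS_\cY|_{\Gamma_1})-\mu(\cQ_\cY|_{\Gamma_1})=\frac{\mu(\cS)-\mu(\cQ)}{m}>0 .
\]

For $I\subset N$ let $\fa_I\subset\Hom(S,Q)$ be spanned by the image of $\bar U\cap T_{I_0\cup I}$. Let $\fb$ be spanned by the images of the $v\in\mathcal V$. By Step 2 these spaces satisfy the assumptions of Subsection \ref{filtrations} and of Proposition \ref{weight}. Note that $\fa_N$ is spanned by the image of $\bar U_1$. Let $\delta$ and $I$ be as in that proposition, and put $J=N\setminus I$.

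\medskip

\emph{Step 4: elementary transformations.} Choose an $\fa_N$-invariant pair $(S',Q')$ with $\Theta=\delta$. Transport it to a $\bar U_j$-invariant pair $(S_j',Q_j')$ at the generic point of $\Gamma_j$, for each $j\in J$. Let
\[
\tilde\cS\subset\cS_\cY,\qquad\tilde\cQ\subset\cQ_\cY,\qquad\tilde\cM\subset\cM
\]
consist of the sections whose restrictions to $\Gamma_j$, $j\in J$, lie in $S'_j$, $Q_j'$ and $\bar U_j\otimes\cO$, respectively. These sheaves are reflexive and $\alpha(\tilde\cM\otimes\tilde\cS)\subset\tilde\cQ$. We have
\[
\det\tilde\cS=\det\cS_\cY\Big(-(s-\dim S')\sum_{j\in J}\Gamma_j\Big),
\]
and similarly for $\tilde\cQ$. Hence
\begin{equation}\label{gain}
\mu(\tilde\cS|_{\Gamma_1})-\mu(\tilde\cQ|_{\Gamma_1})>|J|\,d\,\delta .
\end{equation}

Near a point of $\Gamma_1\cap\Gamma_j$, $j\in J$, write $\cM=\cM'\oplus\cM''$ with $\cM'|_{\Gamma_j}=\bar U_j\otimes\cO$. Then $\tilde\cM=\cM'\oplus\ell_j\cM''$. So a local section of $\cM|_{\Gamma_1}$ lifts to $\tilde\cM$ if its restriction to $\Gamma_1\cap\Gamma_j$ lies in $\bar U_j\otimes\cO$. This applies to the elements of $\bar U\cap T_{I_0\cup I}$ and to those of $\mathcal V$. They give, respectively, regular maps
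\[
\tilde\cS|_{\Gamma_1}\to\tilde\cQ|_{\Gamma_1}\qquad\text{and}\qquad\tilde\cS|_{\Gamma_1}\to\tilde\cQ|_{\Gamma_1}\otimes A .
\]

Let $(S^\lambda,Q^\lambda)$ be the generic fibres of the Harder--Narasimhan filtrations of the ordinary sheaves $\tilde\cS|_{\Gamma_1}$ and $\tilde\cQ|_{\Gamma_1}$. We obtain $\fa_IS^\lambda\subset Q^\lambda$ and $\fb S^\lambda\subset Q^{\lambda-d}$. So for every $\lambda$ the pairs $(S^{\lambda+id},Q^{\lambda+id})$, $i\in\ZZ$, form an $I$-filtration, and its weight is at most $|J|\delta$. Integrating over $\lambda\in[0,d]$ and using (\ref{integral}), we get a contradiction with (\ref{gain}). \qed

\subsection{Proof of Proposition \ref{key} in case (b)}

\begin{Lemma}\label{quotient}
In case (b), every torsion free quotient $\cJ$ of $M_U$ of rank at most $r^2$ has non-negative degree.
\end{Lemma}

\begin{proof}
Suppose that $\deg\cJ<0$. The sheaf $M|_Y/M_U$ is contained in $(V_K/U)\otimes\cO_Y$. So by pushout $M|_Y$ has a torsion free quotient of negative degree and of rank
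\[
l\le r^2+c\le\binom{m+n-1}{n-1}-2 .
\]
Its determinant is the restriction of $\cO_X(G)$ for a Weil divisor $G$ with $G\cdot A^{n-1}<0$. Put $\cG=\pi_*\cO_X(G)$. The preimage of the generic line of $\PP^n$ is an integral curve in $X_{\rm reg}$ on which $G$ is negative. So $H^0(\ell,\cG|_\ell)=0$ for a general line $\ell$.

Let $Y_0\subset\PP^n_K$ be the generic hypersurface of degree $m$, and let $M_0$ be the kernel of $V\otimes\cO_{Y_0}\to\cO_{Y_0}(m)$. By adjunction we get a nonzero map $\bigwedge^lM_0\to\cG|_{Y_0}$ on a big open subset of $Y_0$. We first show that $\cG$ can be replaced by $\cO(-1)$.

Choose coordinates such that $o=(1:0:\dots:0)$ is a general point, and put
\[
\gamma(x_0:x_1:\dots:x_n)=(x_0:\tau x_1:\dots:\tau x_n).
\]
Over $K(\tau)$ the hypersurface $\gamma(Y_0)$ is again generic. So there is a nonzero map $\sigma:\bigwedge^lM_0\to\gamma^*\cG$ on a big open subset of $Y_0\otimes K(\tau)$. Blow up $Y_0\times\Spec K[\tau]_{(\tau)}$ along $x_0=\tau=0$. Then $\gamma$ becomes a morphism to $\PP^n$. It contracts the strict transform $Y_0$ of the special fibre to $o$. It maps a general ruling of the exceptional divisor $E$ isomorphically onto a general line $\ell$ through $o$.

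Multiply $\sigma$ by a power of $\tau$ so that it has order $0$ along $Y_0$, and let $a$ be its order along $E$. We get a map $\bigwedge^lM_0\to\gamma^*\cG(-aE)$, regular wherever $\gamma^*\cG$ is locally free and nonzero on both components. On a ruling $M_0$ is trivial and $\cO(-E)$ has degree $1$. So $H^0(\ell,\cG|_\ell(a))\ne0$, which forces $a\ge1$. On $Y_0$ the sheaf $\gamma^*\cG$ is trivial and $\cO(-E)=\cO(-1)$. Hence $\Hom(\bigwedge^lM_0,\cO_{Y_0}(-1))\ne0$.

We finish with the argument of Green's vanishing theorem \cite[Theorem 3.a.1]{Gr}. We have $M_0=\cO\oplus\bar M$, where $\bar M$ is the kernel of the evaluation map of $\bar V=H^0(\cO_{Y_0}(m))$. The bundle $\bar M$ has rank $\binom{m+n}{n}-2$ and determinant $\cO(-m)$. So $\bigwedge^i\bar M\otimes\cO(m-1)$ has a nonzero section for some
\[
i\ge\binom{m+n}{n}-2-l\ge\binom{m+n-1}{n}=h^0(\cO_{Y_0}(m-1)).
\]
Regard it as an element of $\bar V^{\otimes i}\otimes H^0(\cO_{Y_0}(m-1))$, i.e., as a section $\beta(y_1,\dots,y_i;y)$ of a line bundle on $Y_0^{i+1}$. It vanishes whenever $y=y_j$ for some $j$. But no nonzero section of $\cO_{Y_0}(m-1)$ vanishes at $i$ general points. So $\beta=0$, a contradiction.
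\end{proof}

Now we prove the proposition. All Harder--Narasimhan filtrations below are those of ordinary sheaves.

In characteristic zero, every nonzero subsheaf of $\cHom(\cS^\lambda,\cQ/\cQ^\lambda)$ has negative degree. By Lemma \ref{quotient} the map from $M_U$ to this sheaf is zero. So $(\cS^\lambda,\cQ^\lambda)$ is an invariant pair for every $\lambda$, and (\ref{integral}) gives $\mu(\cS)\le\mu(\cQ)$.

In characteristic $p$, choose $q=p^e$ such that the Harder--Narasimhan filtrations of $F^{e*}\cS$ and $F^{e*}\cQ$ have strongly semistable quotients. We claim that they descend to filtrations of $\varphi^*\cS$ and $\varphi^*\cQ$ on $Y_q$.

Suppose that a step of one of them descends to $\cG_1\subset\cG$ on $Y_{q'}$, where $q'<q$. The sheaf $\cG$ is a pullback from $Y_{pq'}$, so $\cG_1$ has a derivative $M_{q'}\to\cHom(\cG_1,\cG/\cG_1)$. The target has $\mu_{\max}<0$, because its pullback to $Y$ does. By Lemma \ref{quotient} on $Y_{q'}$ the derivative is zero. So $\cG_1$ descends to $Y_{pq'}$, and the claim follows by induction.

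The sheaf $\varphi^*M_U$ is the kernel sheaf associated with a subspace of $(V_q)_{K_q}$ of codimension at most $c$. So Lemma \ref{quotient} on $Y_q$ shows, as before, that $\varphi^*\alpha$ respects the two filtrations. Its generic Kronecker module is semistable, and (\ref{integral}) again gives $\mu(\cS)\le\mu(\cQ)$. \qed

\section{Restriction theorems}

We prove Theorem \ref{Main1} for $\cT$-sheaves, with $\cT$ arbitrary. Fix a finite morphism $\pi:X\to\PP^n$ with $\pi^*\cO(1)=L_1$. Choose $W$ of dimension $3$ in case (a) and of dimension $n+1$ in case (b).

\subsection{Specialization and semistability}\label{specialization}

For a sheaf $\cG$ on a hypersurface put
\[
\chi_L(\cG)=\chi\Big(\prod_{i=2}^{n-1}(1-[L_i^{-1}])\cdot[\cG]\Big).
\]
This function is additive and constant in flat families. If $\dim\cG\le n-2$, it is the degree of the $(n-2)$-cycle of $\cG$. On an integral hypersurface that is regular in codimension one, we have $\chi_L(\cG)=\deg\cG+\rk\cG\cdot\chi_L(\cO)$.

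Let $\cE$ be a reflexive $\cT$-sheaf on $X$. Its restrictions to the members of $|L_1^m|$ form a flat family of pure sheaves. Let $Z$ be a reduced member defined over a field $K$, and let $H_\eta$ be the generic member of $|L_1^m|_K$. Apply properness of the Quot scheme to a valuation centred at $Z$ with residue field $K$. We see that a $\cT$-subsheaf of $\cE|_{H_\eta}$ of rank $s$ specializes to a $\cT$-subsheaf of $\cE|_Z$ defined over $K$. By flatness this subsheaf has the same $\chi_L$, and it has rank $s$ on every component of $Z$.

\begin{Proposition}\label{semistable}
Assume $(*_{r-1,0})$ and let $\cE$ be a semistable reflexive $\cT$-sheaf of rank at most $r$. Then $\cE$ is semistable on every $Y_q$ and on a general $H\in|L_1^m|$.
\end{Proposition}

\begin{proof}
Suppose that $\cE|_Y$ is not semistable, and let $\cS$ be its maximal destabilizing subsheaf. If $\cS$ descends to $Y_q$, then we still have $\mu_{\min}(\cS)>\mu_{\max}(\cE/\cS)$ there. So its derivative vanishes by Theorem \ref{vanishing}. By Lemma \ref{descent}, $\cS$ comes from a subsheaf of $\cE$, which then destabilizes $\cE$. This is a contradiction, and the same proof applies with $Y_q$ in place of $Y$. The last assertion follows by specialization to $Z=\bar Y$ and Lemma \ref{open}.
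\end{proof}

\subsection{Sheaves on a union of two hypersurfaces}

Let $m$ be $r$-large. We write $m=m'+m''$, where $m'$ satisfies $(*_{r-1,0})$ and $m''$ satisfies $(*_{r,r})$. In case (a) we take $m'=r+3$, and in case (b) we take $m'=\lfloor m/2\rfloor$. From now on $V,M,K,Y$ refer to the degree $m''$.

We consider one or two semistable reflexive $\cT$-sheaves on $X$, of the same slope and of ranks at most $r$. Choose a general $B\in|L_1^{m'}|$, defined over $k$. It is normal, our sheaves are semistable on it by Proposition \ref{semistable}, and $B\cap X^\circ$ is big in $B$. The intersection $B_K\cap Y$ is the generic fibre of $\cU|_{B\cap X^\circ}\to V$, so it is integral. Let $\zeta$ be its generic point.

Let $\cC$ be the following category. An object $\cG$ consists of semistable $\cT$-sheaves $\cG_B$ on $B_K$ and $\cG_Y$ on $Y$, together with an isomorphism $\cG_B(\zeta)\simeq\cG_Y(\zeta)$ compatible with $\cT$. We require $\cG_B$ and $\cG_Y$ to have the slopes of the restrictions of our sheaves, and we allow the zero object. The category $\cC$ is abelian of finite length, and the functors $\cG\mapsto\cG_B$ and $\cG\mapsto\cG_Y$ are exact and faithful.

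In the same way we define $\cC_q$, using $B_{K_q}$ and $Y_q$. By Proposition \ref{semistable} our sheaves give objects of every $\cC_q$. We state the next result for $\cC$, but its proof applies to every $\cC_q$.

\begin{Proposition}\label{gluing}
Let $\cS,\cQ$ be objects of $\cC$ of ranks at most $r$. Let
\[
\alpha_B:V_K\otimes\cS_B\to\cQ_B,\qquad\alpha_Y:M\otimes\cS_Y\to\cQ_Y
\]
be morphisms that agree on $M(\zeta)\otimes\cS(\zeta)$. Then both are induced by a single linear map $V_K\to\Hom_\cC(\cS,\cQ)$.
\end{Proposition}

\begin{proof}
We begin with two observations.

(i) \emph{The image of $V_K\to A^{m''}(\zeta)$ has dimension greater than $2r$ over $K$.} The closure of $\zeta$ in $B_K$ is the divisor of the generic section of $V$. So the sections of $A^{m''}$ on $B_K$ vanishing at $\zeta$ are proportional. The image of $B$ under the rational map given by $W$ has dimension at least $\nu=\dim W-2$. Hence the dimension in question is at least $\binom{m''+\nu}{\nu}-1$. This is at least $2r+4$ in case (a) and at least $r^2+r+1$ in case (b).

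(ii) \emph{If $U\subset V_K$ has codimension at most $r$, then $M|_Y/M_U=(V_K/U)\otimes\cO_Y$. Equivalently, $U$ generates $A^{m''}$ in codimension one on $Y$.} By Theorem \ref{vanishing}, (2), the image of $M|_Y\to(V_K/U)\otimes\cO_Y$ is saturated of degree zero. So it is a constant subbundle. No nonzero linear form on $V_K$ vanishes on $M|_Y$, because the sections in $V$ are not all proportional on $Y$. So the map is onto.

\medskip

Let $w:\cQ_B\to\cG$ be a quotient object with a unique simple subobject, and put
\[
U=\{u\in V_K:\ w\circ\alpha_B(u)=0\}.
\]
By Lemma \ref{hom}, $U$ has codimension at most $r$. Let $\cQ^w_B\subset\ker w$ be the image of $U\otimes\cS_B$, and let $\cQ^w_Y$ be the image of $M_U\otimes\cS_Y$. The first is a subobject of $\cQ_B$. The second is a subobject of $\cQ_Y$ by Theorem \ref{vanishing}, (2). By assumption $\cQ^w_Y(\zeta)\subset\cQ^w_B(\zeta)$. We claim that equality holds.

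Otherwise, choose a nonzero linear form $\kappa$ on $\cQ_B^w(\zeta)$ that vanishes on $\cQ_Y^w(\zeta)$. Then $\kappa\circ\alpha_B$ is nonzero on $U\otimes\cS(\zeta)$ and zero on $M_U(\zeta)\otimes\cS(\zeta)$. Trivialize $A$ at $\zeta$. By (ii) there is a nonzero linear form $\sigma$ on $\cS(\zeta)$ such that
\[
\kappa\circ\alpha_B(u)=u(\zeta)\,\sigma\qquad\text{for all }u\in U .
\]
Let $\cS'\subset\cS_B$ be a minimal subobject on whose fibre $\sigma$ is nonzero. It is not a sum of two proper subobjects, so it has a unique maximal proper subobject. By Lemma \ref{hom} we have $\dim\Hom(\cS',\cQ_B)\le r$. If $u\in U$ and $\alpha_B(u)$ vanishes on $\cS'$, then $u(\zeta)=0$. So a subspace of $V_K$ of codimension at most $2r$ vanishes at $\zeta$. This contradicts (i) and proves the claim.

Thus we have a subobject $\cQ^w\subset\cQ$ in $\cC$. Modulo $\cQ^w$, both $\alpha_B$ and $\alpha_Y$ factor through $(V_K/U)\otimes\cS$, by (ii). The two factorizations agree at $\zeta$. So they define a linear map $\psi_w:V_K\to\Hom_\cC(\cS,\cQ/\cQ^w)$.

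Since $\cQ_B$ has finite length, we can choose finitely many quotients $w$ as above whose kernels have zero intersection. Then $\cQ\to\bigoplus_w\cQ/\cQ^w$ is a monomorphism in $\cC$. For $u\in V_K$ the composition of $(\psi_w(u))_w$ with the projection to the cokernel vanishes on $B_K$, so it is zero. Hence $(\psi_w(u))_w$ factors through $\cQ$. This gives the required map.
\end{proof}

\begin{Corollary}\label{faithful}
For our sheaves $\cE_1,\cE_2$ we have $\Hom_\cC(\cE_1,\cE_2)=\Hom(\cE_1,\cE_2)\otimes_kK$.
\end{Corollary}

\begin{proof}
Regard $\Hom_\cC(\cE_1,\cE_2)$ as a subspace of $\Hom(\cE_1|_B,\cE_2|_B)\otimes_kK$. Fix a $k$-basis of $\Hom(\cE_1|_B,\cE_2|_B)$, and let $\phi=(\phi_B,\phi_Y)$ be an element of the reduced echelon basis of this subspace. It is enough to show that $\phi_Y$ comes from $X$.

Suppose that $\phi$ descends to $\cC_q$. The derivatives $\partial_u\phi_B$ along the constant vector fields $u\in V_q$ define a map $\alpha_B$. Let $\alpha_Y$ be the derivative of $\phi_Y$. These maps agree at $\zeta$, because the vector fields in $M_q$ are tangent to $\cU_q|_B$. So Proposition \ref{gluing} applies.

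It shows that $\partial_u\phi_B$ lies in our subspace. All its pivot coordinates are zero, so $\partial_u\phi_B=0$. By the same proposition $\alpha_Y=0$. In characteristic $p$ it follows that $\phi$ descends to $\cC_{pq}$. So by induction all derivatives of $\phi_Y$ vanish, and we conclude by Lemma \ref{descent}.
\end{proof}

\begin{Corollary}\label{simple}
If $\cE$ is stable on $X$, then it is a simple object of $\cC$.
\end{Corollary}

\begin{proof}
Suppose that $\cG\subsetneq\cE$ is a simple subobject. If all composition factors of $\cE$ were isomorphic to $\cG$, then we would have a non-scalar endomorphism $\cE\to\cG\to\cE$. This is excluded by Corollary \ref{faithful}. So the largest subobject $\cS\subset\cE$ with all composition factors isomorphic to $\cG$ is proper. It satisfies $\Hom_\cC(\cS,\cE/\cS)=0$.

Suppose that $\cS$ descends to $\cC_q$. Then $\Hom_{\cC_q}(\cS,\cE/\cS)=0$. As in the previous proof, the derivatives of $\cS_B$ and $\cS_Y$ agree at $\zeta$. By Proposition \ref{gluing} both vanish, and in characteristic $p$ the object $\cS$ descends to $\cC_{pq}$. So by induction and Lemma \ref{descent}, $\cS_Y$ comes from a $\cT$-subsheaf of $\cE$ of smaller rank and the same slope. This contradicts stability.
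\end{proof}

\begin{proof}[Proof of Theorem \ref{Main1} for $\cT$-sheaves]
Let $Z=B_K+\bar Y$. It is a reduced member of $|L_1^m|$ defined over $K$.

In (2), semistability follows from Proposition \ref{semistable}. The restriction map is injective, since $\Hom(\cE_1,\cE_2(-H))=0$. As $\cE_2|_Z$ is pure, $\Hom(\cE_1|_Z,\cE_2|_Z)$ embeds into $\Hom_\cC(\cE_1,\cE_2)$. By Corollary \ref{faithful} and semicontinuity, the restriction map is bijective for general $H$ and for the generic member $H_\eta$ of $|L_1^m|_K$.

By this and Lemma \ref{open}, to prove (1) it is enough to show that $\cE|_{H_\eta}$ is stable. Suppose that it is not. We can assume that $\rk\cE=r$. By Subsection \ref{specialization} there is a $\cT$-subsheaf $\cS_0\subset\cE|_Z$, of the same rank $0<s<r$ on both components, such that
\[
\chi_L(\cS_0)\ge\frac sr\,\chi_L(\cE|_Z)=\frac sr\,\chi_L(\cE|_{B_K})+\frac sr\,\chi_L(\cE|_{\bar Y})-s\deg\zeta .
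\]
Here $\deg\zeta>0$ is the degree of the closure of $\zeta$. Let $\cS_B$ and $\cS_Y$ be the saturations of the images of $\cS_0$ on the two components. The sheaf $\cS_0$ is contained in the kernel of the difference map $\cS_B\oplus\cS_Y\to\cE|_{B_K\cap\bar Y}$. Therefore
\[
\chi_L(\cS_0)\le\chi_L(\cS_B)+\chi_L(\cS_Y)-\dim\big(\cS_B(\zeta)+\cS_Y(\zeta)\big)\cdot\deg\zeta .
\]
The sheaf $\cE$ is semistable on both components. Comparing the two inequalities, we see that $\cS_B$ and $\cS_Y$ have the slopes of the restrictions of $\cE$, and that $\cS_B(\zeta)=\cS_Y(\zeta)$. So they form a proper nonzero subobject of $\cE$ in $\cC$. This contradicts Corollary \ref{simple}.
\end{proof}

\subsection{Logarithmic Higgs sheaves}

\begin{proof}[Proof of Theorem \ref{Main2}]
A logarithmic Higgs sheaf is a $\cT$-sheaf, for $\cT=T_X(\log D)$, whose operators commute. So we already know that $\cE|_H$ is stable (resp.\ semistable) as a $\cT$-sheaf. It remains to deal with subsheaves invariant only under vector fields tangent to $H$. On a big open subset of a general $H$ we have an exact sequence
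\[
0\to T_H(\log D\cap H)\to\cT|_H\to\cO_H(H)\to0 .
\]

Suppose that the assertion fails. Let $\cS\subset\cE|_H$ be the maximal destabilizing Higgs subsheaf. If the restriction is semistable, take instead a proper nonzero saturated Higgs subsheaf of the same slope. With $\cQ=\cE|_H/\cS$ we have $\mu_{\min}(\cS)\ge\mu_{\max}(\cQ)$, where the slopes refer to Higgs sheaves on $H$.

The action of $\cT$ induces a map $\cS\otimes\cO_H(H)\to\cQ$. Since the operators commute, it is a morphism of Higgs sheaves on $H$. It vanishes, because $\cO_H(H)$ has positive degree. So $\cS$ is a $\cT$-subsheaf, which is a contradiction.
\end{proof}

\subsection{A lower bound}

\begin{Example}\label{example}
Let $\Lambda\subset\PP^n$ be a hyperplane and let
\[
\cE=\ker\big(H^0(\Lambda,\cO_\Lambda(m))\otimes\cO_{\PP^n}\to\cO_\Lambda(m)\big).
\]
This is a vector bundle of rank $\binom{m+n-1}{n-1}$ and degree $-1$ with no sections. A reflexive subsheaf of degree zero of a trivial bundle is trivial. So all nonzero subsheaves of $\cE$ have degree at most $-1$, and $\cE$ is stable in every characteristic.

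If $H=\{f=0\}$ is a general hypersurface of degree $m$, then $f|_\Lambda$ defines a nonzero section of $\cE|_H$. Hence $\cE|_H$ is not even semistable. On $\PP^2$ this gives, for every $r\ge2$, a stable bundle of rank $r$ that is unstable on a general curve of degree $r-1$.
\end{Example}

\end{document}
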